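\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\from}{\colon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bdy}{\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Scal}{\operatorname{Scal}}

\title{Limits of hyperbolic homology spheres}
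\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the Benjamini--Schramm limits of hyperbolic homology 3-spheres among random hyperbolic 3-manifolds of superlinear volume growth. Such a random manifold is a limit of integral homology spheres, or of knot complements in them, if and only if it is a limit of finite volume manifolds whose mod $p$ first homology, modulo cusps, is sublinear in volume for every prime $p$. For rational homology spheres, and limits with injectivity radius bounded below, the only obstruction is the first $L^2$-Betti number. As an application, a $\ZZ^d$-cover of a closed hyperbolic 3-manifold, $d\geq 2$, is a limit of integral homology spheres exactly when its Alexander polynomial is primitive.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

How much does the homology of a hyperbolic 3-manifold restrict its geometry? One way to make the question precise is to ask what can be seen from a typical point of a very large homology sphere, or of a very large knot complement. That is, one asks for their Benjamini--Schramm limits.

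Purcell and Souto \cite{PurcellSouto} showed that $\HH^3$, among many other manifolds, is a geometric limit of knot complements in $\SSS^3$, while Kent and Souto \cite{KentSouto} found restrictions on such limits. These results concern a well chosen base point. For a random base point, Brock and Dunfield \cite{BrockDunfield} proved that $\HH^3$ is a limit of integral homology spheres, and Kent and Purcell \cite{KentPurcell} proved that it is a limit of knot complements in $\SSS^3$. Both constructions place long product regions, modeled on a fibered manifold, inside a Heegaard splitting. They do not say which other geometries can occur.

In this paper we answer that question for homology spheres, and for knots in them, provided the limit has more than linear volume growth.

We need some terminology; see \cite{ABBGNRS} for background. All 3-manifolds are oriented. A hyperbolic 3-manifold with a base frame corresponds to a discrete torsion-free subgroup of $G=\PSL(2,\CC)$, and geometric convergence is convergence in the compact space $\Sub(G)$ of closed subgroups. If $M$ has finite volume, a uniformly random frame determines a probability measure $\mu_M$ on $\Sub(G)$. A \emph{random hyperbolic 3-manifold} is a conjugation invariant probability measure $\mu$ concentrated on discrete torsion-free subgroups. It is the \emph{limit} of the manifolds $M_i$ if $\mu_{M_i}\to\mu$ weakly.

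Fix $\epsilon_0>0$ smaller than the Margulis constant. The \emph{thick part} of a manifold consists of the points lying on no essential loop shorter than $\epsilon_0$. We say $\mu$ has \emph{superlinear growth} if almost surely the balls in the path metric of the thick part satisfy $\vol B(x,r)/r\to\infty$. When the injectivity radius is bounded below, one may equally use balls in the whole manifold.

Finally, for $M$ of finite volume and a field $\FF$, let $b(M;\FF)$ be the dimension of the quotient of $H_1(M;\FF)$ by the classes carried by the cusps.

\begin{theorem}\label{Thm:Main}
Let $\mu$ be a random hyperbolic 3-manifold of superlinear growth. The following are equivalent.
\begin{enumerate}
\item $\mu$ is a limit of closed hyperbolic integral homology spheres.
\item $\mu$ is a limit of hyperbolic knot complements in integral homology spheres.
\item $\mu$ is a limit of finite volume hyperbolic 3-manifolds $M_i$ such that
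\[ \frac{b(M_i;\FF_p)}{\vol(M_i)}\longrightarrow 0 \quad\text{for every prime } p. \]
\end{enumerate}
The same holds for rational homology spheres, with $\QQ$ in place of the fields $\FF_p$.
\end{theorem}

No rate of convergence, and no uniformity in $p$, is required in (3). Note that one cannot simply perform surgery on generators of $H_1(M_i)$. There are few of them, but their total length may far exceed the volume. Nor does it help to alter $M_i$ inside disjoint balls, since the result maps back to $M_i$ with degree one and so has at least as much homology.

In the rational case, condition (3) is a property of the limit itself. Suppose $\mu$ is a limit of finite volume manifolds $M_i$, and its injectivity radius is almost surely bounded below by a positive constant. Ab\'ert, Bergeron, Biringer, and Gelander \cite{ABBG} show that $\dim H_1(M_i;\QQ)/\vol(M_i)$ then converges. Since two sequences can be interleaved, the limit $\beta(\mu)$ depends only on $\mu$. It is the first \emph{$L^2$-Betti number} of $\mu$.

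\begin{corollary}\label{Cor:Rational}
Let $\mu$ be a limit of finite volume hyperbolic 3-manifolds, with superlinear growth and injectivity radius bounded below. Then $\mu$ is a limit of rational homology spheres if and only if $\beta(\mu)=0$.
\end{corollary}

A regular cover of a closed hyperbolic manifold becomes a random manifold on choosing a random frame in a fundamental domain. For these, the criteria are concrete.

\begin{corollary}\label{Cor:Covers}
Let $\widehat M$ be a regular cover of a closed hyperbolic 3-manifold, whose deck group $Q$ is residually finite and not virtually cyclic.
\begin{enumerate}
\item $\widehat M$ is a limit of rational homology spheres if and only if it has no nonzero square integrable harmonic 1-form.
\item If $Q$ is amenable, then $\widehat M$ is a limit of integral homology spheres if and only if each of its compact subsets embeds in an integral homology sphere.
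\item If $Q\cong\ZZ^d$, these conditions hold if and only if the Alexander polynomial of the cover is primitive, i.e.\ its coefficients have greatest common divisor one.
\end{enumerate}
\end{corollary}

Two questions remain open. We do not determine which of these limits arise from knots in $\SSS^3$ itself. We also do not treat limits of linear growth, such as infinite cyclic covers; the growth hypothesis enters through Lemma~\ref{Lem:Tree}.

\subsection{Organization and proof outline}

Given a manifold $M$ with little homology, we take a connected sum of many copies of $M$, performed along a tree that has small total length but comes close to every point. A few short curves then identify the homology of each copy with that of the next. Long curves are needed to generate what remains, but only in one copy. As with the fixed pieces in \cite{BrockDunfield, KentPurcell}, their contribution becomes negligible when the number of copies grows. We drill out all these curves and fill to obtain a homology sphere.

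We do not build a model for the resulting hyperbolic metric. Instead, Section~\ref{Sec:Stability} shows that an upper bound on its volume is enough to determine its local geometry. Section~\ref{Sec:Drilling} gives the tools for bounding the volume and for filling. The tree and the curves are constructed in Section~\ref{Sec:Topological}, and the results above are proved in Section~\ref{Sec:Spheres}.

\section{Volume and local geometry}\label{Sec:Stability}

Fix a metric $\dist$ inducing the weak topology on probability measures on $\Sub(G)$. The measure $\mu_O$ is defined for a finite volume hyperbolic orbifold $O$ just as for a manifold. Let $W_m(M)$ be the wedge of $m$ copies of $M$, joined at the same base point. A map from a closed 3-manifold to $W_m(M)$ has a \emph{degree} on each summand, obtained by collapsing the others.

This section is devoted to a stable form of volume rigidity, with constants independent of the manifolds involved.

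\begin{proposition}\label{Prop:Stability}
For every $\epsilon>0$ there are $\delta>0$ and $V_0$ with the following property. Let $M$ be a closed hyperbolic 3-manifold of volume $V\geq V_0$, and let $O$ be a closed oriented hyperbolic 3-orbifold. Suppose that the underlying space of $O$ has a map $f$ to $W_m(M)$ with positive degree on each summand, and that $\vol(O)\leq(1+\delta)mV$. Then $\dist(\mu_O,\mu_M)\leq\epsilon$.
\end{proposition}

We use the barycenter method of Besson, Courtois, and Gallot \cite{BCG}, including their analysis of the equality case. Barycenters in trees of spaces were applied to connected sums by Pieroni \cite{Pieroni}. We give the details, since we need uniform estimates.

Write $O=\Gamma\backslash\HH^3$ and $W=W_m(M)$, and let $\rho\from\Gamma\to\pi_1(W)$ be induced by $f$. The universal cover $\widetilde W$ is a proper CAT($-1$) space. It is a union of copies of $\HH^3$, which we call \emph{sheets}, joined in the pattern of a tree along the set $\calC$ of lifts of the base point.

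\begin{lemma}\label{Lem:Natural}
For $0<\delta\leq1$ there is a continuous $\rho$-equivariant map $F\from\HH^3\to\widetilde W$, smooth where $F(x)\notin\calC$, such that the following hold at such points, with estimates independent of $M$, $O$, $m$, and $f$.
\begin{enumerate}
\item $|\Jac F(x)|\leq1+\delta$.
\item If $\delta$ is small and $\Jac F(x)$ is close to $1$, then $dF_x$ is close to an orientation preserving linear isometry.
\item If in addition $d(F(x),\calC)\geq1$, the second derivative of $F$ at $x$ is bounded by a universal constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $s\in(2,3)$ by $(s/2)^3=1+\delta$. Fix $o\in\HH^3$, a point $w_0\in\calC$, and a positive function $\theta$ on $\calC$ with $\sum_w\theta(w)(1+d(w_0,w))<\infty$. For $w\in\calC$ put
\[ a_w(x)=\sum_{\gamma\in\Gamma}\bigl(\cosh d(x,\gamma o)\bigr)^{-s}\,\theta\bigl(\rho(\gamma)^{-1}w\bigr). \]
These functions are smooth and positive. They satisfy $|\nabla a_w|\leq s\,a_w$, and each higher derivative is bounded by a universal multiple of $a_w$.

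Because $s>2$ and $\Gamma$ is cocompact, the function $y\mapsto\sum_w a_w(x)\,d(y,w)$ on $\widetilde W$ is finite and proper. It is strictly convex, since in no sheet do the points of $\calC$ lie on a line. Let $F(x)$ be its unique minimum. Then $F$ is continuous and equivariant.

Suppose $y=F(x)$ lies in a sheet $Y$ and not in $\calC$. For $w\in Y\cap\calC$, let $b_w$ be the sum of the $a_{w'}$ over all $w'\in\calC$ whose nearest point in $Y$ is $w$. The $b_w$ obey the same derivative bounds as the $a_w$. If $u_w$ denotes the unit gradient of $d(\cdot,w)$, then $y$ is characterized by $\sum b_w(x)u_w(y)=0$. Set $p_w=b_w/\sum_{w'}b_{w'}$, and
\[ H=\sum p_w\,u_w\otimes u_w,\qquad H'=\sum p_w\,d\log b_w\otimes d\log b_w, \]
\[ A=\sum p_w\coth d(y,w)\,(I-u_w\otimes u_w). \]
Then $H$ is positive definite with trace $1$, the trace of $H'$ is at most $s^2$, and $A\geq I-H>0$. By the implicit function theorem $F$ is smooth near $x$, and
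\begin{equation}\label{Eqn:dF}
A\circ dF=-\sum p_w\,u_w\otimes d\log b_w .
\end{equation}
By the Cauchy--Schwarz inequality, the right side equals $H^{1/2}PH'^{1/2}$ for some linear map $P$ of norm at most one.

Let $\sigma_2$ and $\sigma_3=\det H$ be the elementary symmetric functions of the eigenvalues $h_1,h_2,h_3$ of $H$. As $\sum h_j=1$, we have $\sigma_2\geq9\sigma_3$ and $\sigma_2^2\geq3\sigma_3$. Hence
\begin{equation}\label{Eqn:Det}
\det A\geq\det(I-H)=\sigma_2-\sigma_3\geq\tfrac89\sigma_2\geq 8\cdot3^{-3/2}(\det H)^{1/2}.
\end{equation}
Together with $\det H'\leq(s^2/3)^3$ and $|\det P|\leq1$, this gives $|\Jac F|\leq(s/2)^3$, which is (1).

Under the hypothesis of (2), all these inequalities are sharp up to a factor near one. In particular $\sum 1/h_j=\sigma_2/\sigma_3$ is near $9$, so $H$ is near $I/3$. It follows that $A$ is near $2I/3$, that $H'$ is near $s^2I/3$, and that $P$ is nearly orthogonal. Thus $dF$ is near $P$, proving (2).

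For (3), differentiate \eqref{Eqn:dF}. Here $A^{-1}$ and $dF$ are bounded, the first two derivatives of $\log b_w$ are bounded, and so are the derivatives of $u_w$ and $\coth d(\cdot,w)$, because $d(y,w)\geq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Stability}]
The map $F$ descends to a map $O\to W$, homotopic to $f$ by the geodesic homotopy. Let $J=\max(\Jac F,0)$, with $J=0$ where $F(x)\in\calC$, and let $\Delta=1+\delta-J\geq0$. For $y\in W$, let $\nu(y)$ count the preimages of $y$ in $O$ at which $J>0$. The degrees are positive, so $\nu\geq1$ almost everywhere, and
\[ mV\leq\int_W\nu=\int_OJ\leq(1+\delta)\vol(O)\leq(1+3\delta)mV. \]
Therefore
\begin{equation}\label{Eqn:Deficit}
\int_O\Delta\leq3\delta mV\qquad\text{and}\qquad\int_W(\nu-1)\leq3\delta mV.
\end{equation}

Fix a large $R$ and then a small $\tau>0$, and assume $\delta\leq\tau$. By Lemma~\ref{Lem:Natural}, at points where $\Delta\leq2\tau$ and $d(F(x),\calC)\geq1$, we have $\|dF\|\leq2$ and $|\nabla\Delta|\leq C_0$, with $C_0$ universal. Let $r_0=\min(1,\tau/2C_0)$, and let $\tau'$ be $\tau/2$ times the volume of a ball of radius $r_0$. Call $x\in\HH^3$, or its image in $O$, \emph{good} if
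\[ \Delta(x)<\tau,\qquad\int_{B(x,R+1)}\Delta<\tau',\qquad d(F(x),\calC)>2R+4,\qquad\nu(F(x))=1. \]

Most points are good. Indeed, by \eqref{Eqn:Deficit} and Fubini's theorem, the first two conditions fail on volume at most $C(R,\tau)\delta mV$. The points of $W$ that lie within $2R+4$ of the base point, or have $\nu\geq2$, carry $\nu$-mass at most $m\,C(R)+9\delta mV$. Their preimage in $\{J\geq1/2\}$ has at most twice this volume. So the proportion of $O$ that is not good tends to zero as $\delta\to0$ and $V\to\infty$, with $R$ and $\tau$ fixed.

If $x$ is good, then $\Delta<\tau$ on all of $B(x,R)$. If not, take a point $x'$ nearest to $x$ where this fails. Then $F$ is 2-Lipschitz on the segment from $x$ to $x'$, so $d(F(x'),\calC)>4$ and $\Delta(x')=\tau$. The gradient bound keeps $\Delta$ between $\tau/2$ and $3\tau/2$ on $B(x',r_0)$, contradicting the second condition.

Thus $F$ maps $B(x,R)$ into a single sheet $Y$, missing $\calC$. By Lemma~\ref{Lem:Natural} and the Arzel\`a--Ascoli theorem, it is uniformly close there to an orientation preserving isometry, with an error that tends to zero with $\tau$. Use this isometry to identify $Y$ with $\HH^3$, so that $F(x)=x$ and $F$ is close to the identity on $B(x,R)$. The stabilizer $\Gamma_Y$ of $Y$ is a Kleinian group with quotient $M$. We compare it with $\Gamma$.

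If $\gamma\in\Gamma$ moves $x$ at most $R/3$, then $\rho(\gamma)F(x)=F(\gamma x)$ lies in $Y-\calC$, so $\rho(\gamma)\in\Gamma_Y$. The equation $\rho(\gamma)F=F\gamma$ shows that $\rho(\gamma)$ is close to $\gamma$. Conversely, suppose $\lambda\in\Gamma_Y$ moves $x$ at most $R/4$. Then $\lambda x=F(x')$ for some $x'\in B(x,R/3)$, and $J(x')>0$. Since $\nu(F(x))=1$, we have $x'=\gamma x$ for some $\gamma\in\Gamma$. The group $\pi_1(W)$ acts freely, so $\lambda=\rho(\gamma)$, and $\lambda$ is close to $\gamma$.

Hence, for $R$ large and $\tau$ small, the framed spaces $(O,x)$ and $(M,F(x))$ are as close in $\Sub(G)$ as we wish, for every pair of corresponding frames. On the good set, $F$ is injective with Jacobian within $\tau$ of $1$. As $\vol(O)/mV$ is close to $1$, the image of the good set fills nearly all of $W$. So for each continuous function on $\Sub(G)$, the integrals against $\mu_O$ and $\mu_M$ are as close as we wish, uniformly in $M$ and $O$.
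\end{proof}

\section{Drilling and filling}\label{Sec:Drilling}

From now on, $\Lambda$ denotes either $\ZZ$ or $\QQ$. If $E$ is a compact 3-manifold whose boundary is a possibly empty union of tori, let $v(E)$ be the total volume of the hyperbolic pieces in its prime and torus decomposition. We first reduce our problem to finding a link whose exterior has small $v$.

\begin{proposition}\label{Prop:Link}
Let $\epsilon$, $\delta$, $M$, and $V$ be as in Proposition~\ref{Prop:Stability}. Suppose that $Z$ is a closed 3-manifold with a map $f\from Z\to W_n(M)$ of degree one on each summand. Let $L\subset Z$ be a link whose exterior $E$ satisfies $v(E)<(1+\delta)nV$.
\begin{enumerate}
\item Some hyperbolic piece $X$ of $E$ has $\dist(\mu_X,\mu_M)\leq\epsilon$.
\item If the components of $L$ generate $H_1(Z;\Lambda)$, there is a closed hyperbolic $\Lambda$-homology sphere $N$ with $\dist(\mu_N,\mu_M)\leq2\epsilon$.
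\end{enumerate}
\end{proposition}

We use Thurston's hyperbolic Dehn filling theorem \cite{Thurston} in the following form. As the filling slopes, or the orders of the cone singularities, tend to infinity, the fillings of $X$ are eventually hyperbolic and converge to $X$ both geometrically and in volume. In particular their measures converge to $\mu_X$; compare \cite{BGS}. The next lemma is standard.

\begin{lemma}\label{Lem:Fill}
Let $X$ be a finite volume hyperbolic 3-manifold such that $H_1(X;\Lambda)$ is generated by the cusps. Then $\mu_X$ is a limit of closed hyperbolic $\Lambda$-homology spheres.
\end{lemma}

\begin{proof}
We fill one cusp at a time. Let $T$ be a boundary torus, and let $B$ be the quotient of $H_1(X;\Lambda)$ by the other cusps. Over any field, the kernel of $H_1(\bdy X)\to H_1(X)$ is Lagrangian, and so is too large to lie in $H_1(\bdy X-T)$. Thus the image of $H_1(T)$, modulo the other cusps, has dimension at most one over every field. This image generates $B$, so $B$ is a cyclic $\Lambda$-module.

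Choose a basis $a,b$ of $H_1(T;\ZZ)$ with $a$ generating $B$ and $b$ mapping to zero. Filling along any slope $a+kb$ gives a manifold whose first homology over $\Lambda$ is generated by the remaining cusps. Take $k$ large and repeat.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Link}]
Cut $E$ along spheres and tori into its geometric pieces $X_a$, capping the spheres with balls. Abelian subgroups of $\pi_1(W_n(M))$ are cyclic, so on each torus some slope is killed by $f$. On $\bdy E$ take the meridians. Fill every piece along these slopes, obtaining closed manifolds $\overline X_a$. Since $W_n(M)$ is aspherical, $f$ extends over the added balls and solid tori. Use the same extension on the two sides of each cutting surface, and the original map near $L$. Then, on each summand, the degrees of the $\overline X_a$ add up to one.

If $X_a$ is not hyperbolic, $\overline X_a$ has zero simplicial volume and its degrees vanish. For hyperbolic $X_a$, let $m_a$ be the number of summands on which $\overline X_a$ has positive degree. Then $\sum m_a\geq n$, while $\sum\vol(X_a)<(1+\delta)nV$. So some piece $X=X_a$ has $\vol(X)<(1+\delta)m_aV$.

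Give the cores of the filling solid tori cone angle $2\pi/k$. For large $k$ we obtain closed hyperbolic orbifolds with underlying space $\overline X_a$, satisfying the same volume bound. Collapse the summands of nonpositive degree and apply Proposition~\ref{Prop:Stability}. Letting $k\to\infty$ proves (1).

Under the hypothesis of (2), $H_1(E;\Lambda)$ is generated by $\bdy E$. Then every closed surface in $E$ separates. Collapse to a point each component of the complement of the piece $X$, and each torus of $\bdy E$ lying in $X$. This maps $H_1(E;\Lambda)$ onto $H_1(X;\Lambda)/H_1(\bdy X;\Lambda)$, and it kills $H_1(\bdy E;\Lambda)$. So the latter quotient is zero, and Lemma~\ref{Lem:Fill} gives (2).
\end{proof}

We bound $v(E)$ by scalar curvature, as in the drilling estimates of Agol, Storm, Thurston, and Dunfield \cite{AST} and of Viaggi \cite{Viaggi}. For a Riemannian metric $g$, let $\Scal_-$ be the negative part of its scalar curvature, and put
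\[ I(g)=\int(\Scal_-/6)^{3/2}\,d\vol_g . \]
For a hyperbolic metric this is the volume.

\begin{lemma}\label{Lem:Perelman}
If $g$ is a metric on $E$ that is a product near $\bdy E$, then $v(E)\leq I(g)$.
\end{lemma}

\begin{proof}
Doubling multiplies both sides by two, so we may assume $E$ is closed. Perelman's work gives $v(E)\leq\vol(g')\,(\max\Scal_-/6)^{3/2}$ for every metric $g'$; see \cite[Theorem~3.1]{AST} and \cite{KleinerLott}. Take $g'$ to be a Yamabe metric conformal to $g$. It has constant scalar curvature, and by H\"older's inequality
\[ \Scal(g')\vol(g')^{2/3}=\inf_u\frac{\int 8|\nabla u|^2+\Scal(g)\,u^2}{\|u\|_6^2}\geq-6\,I(g)^{2/3}. \qedhere \]
\end{proof}

For $0<r\leq1$, call a link in a hyperbolic manifold \emph{$r$-regular} if its normal exponential map embeds the closed normal disc bundle of radius $r$, and its curvature vector and the first two derivatives of that vector have norm at most $1/r$.

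\begin{lemma}\label{Lem:Regular}
Let $L$ be an $r$-regular link. One can remove a tubular neighborhood of $L$ and alter the metric within distance $r$ of $L$, so that it is a product near the new boundary and $I$ increases by at most $C(r)\len(L)$.
\end{lemma}

\begin{proof}
In cylindrical coordinates about $L$, defined by a parallel normal frame, the metric is
\[ dt^2+\sinh^2t\,d\theta^2+(\cosh t-\kappa(z,\theta)\sinh t)^2\,dz^2, \]
where $\kappa$ is the radial component of the curvature vector. For $t\leq r/2$ the last coefficient is bounded away from zero. Use a cutoff function of $t$ on $[r/4,r/2]$ to interpolate to $dt^2+r^2d\theta^2+dz^2$, and remove $\{t<r/8\}$. This model is invariant under rotation in $\theta$, so the construction is independent of the frame. The new curvature, and the new volume per unit length, are bounded in terms of $r$.
\end{proof}

\section{The topological construction}\label{Sec:Topological}

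Here we build the link required by Proposition~\ref{Prop:Link}. For $M$ closed and $\eta>0$, let $S$ be the union of the closed geodesics shorter than $\eta$, and let $A_\eta(M)$ be the quotient of $H_1(M;\ZZ)$ by their classes. The fields under consideration are all the $\FF_p$ if $\Lambda=\ZZ$, and $\QQ$ if $\Lambda=\QQ$.

\begin{proposition}\label{Prop:Construction}
Let $M_i$ be closed hyperbolic 3-manifolds whose limit $\mu$ has superlinear growth. Suppose that for each $\eta>0$ and each field $\FF$ under consideration,
\begin{equation}\label{Eqn:Small}
\dim\bigl(A_\eta(M_i)\otimes\FF\bigr)/\vol(M_i)\longrightarrow0 .
\end{equation}
Then for every $\delta>0$ and all large $i$ there are an integer $n$, a closed manifold $Z$ mapping to $W_n(M_i)$ with degree one on each summand, and a link $L\subset Z$ whose components generate $H_1(Z;\Lambda)$ and whose exterior $E$ has $v(E)<(1+\delta)\,n\vol(M_i)$.
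\end{proposition}

Write $M=M_i$ and $V=\vol(M)$. Note $V\to\infty$, since $\mu$ almost surely has infinite volume. Constants $C$ are universal, and subscripts indicate any other dependence.

Take $\eta$ so small that the components of the $(\epsilon_0/2)$-thin part containing $S$ are tubes of radius at least $2$. These tubes are disjoint and have volume bounded below. Hence $S$ is $1$-regular and
\begin{equation}\label{Eqn:Short}
\len(S)\leq C\eta V.
\end{equation}
Let $M^0$ be the complement of their interiors. It has bounded geometry, up to and including its boundary, with bounds depending only on $\eta$. So it has a smooth triangulation of bounded geometry with at most $C_\eta V$ simplices; compare \cite[Section~5.11]{Thurston} and \cite{Breslin}. Distances between vertices will be measured in the 1-skeleton.

\begin{lemma}\label{Lem:Tree}
Given $\eta$ and $\sigma>0$, there is an integer $\ell$ such that for all large $i$, the 1-skeleton of $M^0$ contains a tree $T$ with at most $\sigma V$ vertices that comes within $4\ell$ of every vertex.
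\end{lemma}

\begin{proof}
Fix a large number $k$. Call a vertex \emph{exceptional} if its ball of radius $\ell$ has fewer than $k\ell$ vertices. We claim that $\ell$ can be chosen so that at most $V/k$ vertices are exceptional, for all large $i$.

To see this, consider the following condition on a pointed manifold. Either the base point lies outside the thick part, or its ball of radius $r$, in the path metric on the set of points where all essential loops are longer than $\epsilon_0/2$, has volume greater than $k'r$. The condition is open in the geometric topology. For any fixed $k'$, its $\mu$-probability tends to one as $r\to\infty$. Hence, for $r$ large and then $i$ large, it holds on all but an arbitrarily small proportion of $M$. Now each vertex is joined in $M^0$, by a path of length at most $C_\eta$, to a ball of definite radius in the thick part, and each point lies in at most $C_\eta$ of these balls. If the condition holds somewhere in the ball, and $k'$ and $\ell/r$ are suitable constants depending on $\eta$ and $k$, then the vertex is not exceptional. The claim follows.

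Choose a maximal set of vertices, called \emph{centers}, at pairwise distance more than $4\ell$. Their balls of radius $2\ell$ are disjoint. If such a ball has fewer than $k\ell$ vertices, then the concentric ball of radius $\ell$ consists of exceptional vertices, and there are at least $\ell$ of them when $i$ is large. So there are at most $(C_\eta+1)V/k\ell$ centers.

Every vertex is within $4\ell$ of a center. Therefore the centers can be connected by paths of length at most $8\ell+1$, using fewer paths than centers. A spanning tree $T$ of the union of these paths has at most $9(C_\eta+1)V/k$ vertices. Take $k$ large.
\end{proof}

Extend $T$ to a spanning tree $T^+$ of the 1-skeleton, in which every vertex is within $4\ell$ of $T$. Each edge $e$ outside $T^+$ determines a loop in $T^+\cup e$. The classes $[e]$ of these loops generate $H_1(M^0;\ZZ)$, and hence generate $A_\eta(M)=H_1(M^0)/H_1(\bdy M^0)$.

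\begin{lemma}\label{Lem:Edges}
Given $\eta$ and $\sigma>0$, for all large $i$ and any spanning tree $T^+$, there is a set $\calE$ of at most $\sigma V$ edges whose classes generate $A_\eta(M)\otimes\Lambda$.
\end{lemma}

\begin{proof}
For $\Lambda=\QQ$ this is immediate from \eqref{Eqn:Small}. Let $\Lambda=\ZZ$, and write $A=A_\eta(M)$.

The group $A$ is the first homology of the complex obtained by coning off each boundary torus of $M^0$. Extend $T^+$ to a spanning tree of this complex. We get a presentation of $A$ whose generators include the $[e]$, with at most $C_\eta V$ relations, each having at most three nonzero coefficients, all $\pm1$. Killing some of the $[e]$ deletes columns of the presentation matrix. If the resulting quotient is finite, its order divides a nonzero maximal minor. By Hadamard's inequality the order is at most $3^{C_\eta V}$.

Fix $q\geq2$. For each prime $p\leq q$, choose edges giving a basis of $A\otimes\FF_p$. The quotient of $A$ by all these edges is finite, and its order has no prime factor up to $q$. As long as the quotient is nonzero, add an edge that is nonzero in it. Each addition divides the order by more than $q$. In all we use at most
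\[ \sum_{p\leq q}\dim(A\otimes\FF_p)+\frac{C_\eta V\log3}{\log q} \]
edges. Choose $q$ large, and then use \eqref{Eqn:Small} for the finitely many primes $p\leq q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Construction}]
Let $T$, $T^+$, and $\calE$ be as above. The parameters will be chosen at the end.

\smallskip\noindent\emph{The curves.}
Thicken $T$ to a narrow ribbon, which is an embedded disc $D\supset T$, and let $K=\bdy D$. Since the triangulation has bounded geometry, we can do this so that $K$ is $r$-regular, with $r$ depending only on $\eta$, and $\len(K)\leq C_\eta|T|$. Here $|T|$ is the number of vertices. Choose a positive side of $D$.

For $e\in\calE$, let $\alpha_e$ be the path consisting of $e$ and the paths in $T^+$ from its ends to $T$. It has at most $8\ell+1$ edges, and it represents $[e]$ in $H_1(M,D)=H_1(M)$. Take two arcs following $\alpha_e$, with the same pair of endpoints in $D$ and with interiors disjoint from $D$. Let the first meet $D$ from the positive side at both ends. Let the second meet $D$ from the negative side at both ends, passing around the edge of the ribbon to get there. Their union is a closed curve $c_e$.

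Each vertex lies on at most $C_{\eta,\ell}$ of the paths $\alpha_e$. So we may arrange that the $c_e$ are disjoint, have length at most $C_{\eta,\ell}$, and form an $r'$-regular link, with $r'$ depending only on $\eta$ and $\ell$. We may also arrange that the neighborhoods of $S$, $K$, and $\bigcup c_e$, of radii $1$, $r$, and $r'$, are disjoint. Finally, choose any link $L_0$, disjoint from $D$ and from these neighborhoods, whose components generate $H_1(M;\ZZ)$.

\smallskip\noindent\emph{The manifold.}
Take $n$ copies of $M$ cut open along $D$, indexed by $\ZZ/n\ZZ$. Glue the positive side of $D$ in copy $j$ to the negative side in copy $j+1$. The result $Z$ is a cyclic cover of $M$ branched over $K$; it is the connected sum of $n$ copies of $M$. The preimage of $D$ is a union of $n$ discs with common boundary, so it is connected and simply connected. Collapsing it gives a map $Z\to W_n(M)$ that has degree one on each summand and induces an isomorphism
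\[ H_1(Z)\cong\bigoplus_j H_1(M)_j . \]

Let $L\subset Z$ be the full preimage of $S\cup K\cup\bigcup_{e\in\calE}c_e$, together with the lift of $L_0$ to copy $1$ only.

Modulo the lifts of $S$, the group $H_1(Z;\Lambda)$ becomes $\bigoplus_j(A_\eta(M)\otimes\Lambda)_j$. A lift of $c_e$ runs along its first arc in copy $j$ and returns along its second arc in copy $j+1$. So it represents $[e]_j-[e]_{j+1}$. The classes $[e]$ generate $A_\eta(M)\otimes\Lambda$, so these lifts identify all $n$ summands with one another. The remaining summand is generated by the lift of $L_0$. Thus the components of $L$ generate $H_1(Z;\Lambda)$.

\smallskip\noindent\emph{The volume.}
Apply Lemma~\ref{Lem:Regular} to $S$, $K$, and $\bigcup c_e$. Using \eqref{Eqn:Short}, we obtain a metric $g$ on the exterior of their union with
\[ I(g)\leq V+C\eta V+C_\eta|T|+C_{\eta,\ell}|\calE|. \]
Pull $g$ back to the $n$-fold cover, and apply Lemma~\ref{Lem:Regular} once more to the lift of $L_0$, which is regular at some scale. This last step increases $I$ by an amount $C'$ that depends on $M$ and $L_0$, but not on $n$. By Lemma~\ref{Lem:Perelman},
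\[ v(E)\leq n\bigl(V+C\eta V+C_\eta|T|+C_{\eta,\ell}|\calE|\bigr)+C'. \]

First choose $\eta$ with $C\eta<\delta/4$. Next use Lemma~\ref{Lem:Tree} to choose $\ell$ so that $C_\eta|T|<\delta V/4$ for all large $i$. By Lemma~\ref{Lem:Edges}, for all large $i$ we may take $C_{\eta,\ell}|\calE|<\delta V/4$. For each such $i$, choose $n$ with $C'<\delta nV/4$. Then $v(E)<(1+\delta)nV$.
\end{proof}

\section{Geometric homology spheres}\label{Sec:Spheres}

It remains to assemble these results.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Take $\Lambda=\ZZ$ for the integral statement and $\Lambda=\QQ$ for the rational one. The first homology over $\Lambda$ of a knot complement in a $\Lambda$-homology sphere is generated by the meridian, so (2) implies (3).

Assume (3). Replace each cusped $M_i$ by a closed Dehn filling along slopes so long that the cores are shorter than $1/i$, the volume changes by at most $1$, and the measure moves by at most $1/i$. The limit is still $\mu$. Once $1/i<\eta$, the new group $A_\eta(M_i)$ is a quotient of the old first homology modulo cusps. Hence \eqref{Eqn:Small} holds.

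Given $\epsilon>0$, take $\delta$ and $V_0$ from Proposition~\ref{Prop:Stability}. For all large $i$ we have $\vol(M_i)\geq V_0$, and Proposition~\ref{Prop:Construction} supplies the hypotheses of Proposition~\ref{Prop:Link}. So there is a closed hyperbolic $\Lambda$-homology sphere $N$ with $\dist(\mu_N,\mu_{M_i})\leq2\epsilon$. Letting $\epsilon\to0$ and $i\to\infty$ proves (1).

Finally, assume (1), and let $N_i$ be homology spheres with limit $\mu$. Let $\gamma_i$ be a shortest closed geodesic of $N_i$. Comparing with the volume of an embedded ball shows that $\len(\gamma_i)\leq\log\vol(N_i)+C$. A shortest geodesic is simple and has an embedded tube of any radius less than a quarter of its length. If it is very short, the Margulis lemma provides a large tube instead. So $\gamma_i$ is $r$-regular for a universal $r$. Its complement is hyperbolic \cite{Kojima}, and Lemmas~\ref{Lem:Perelman} and~\ref{Lem:Regular} give
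\[ \vol(N_i-\gamma_i)\leq\vol(N_i)+C\len(\gamma_i)=(1+o(1))\vol(N_i). \]
By Proposition~\ref{Prop:Link}(1), with $n=1$ and $Z=N_i$, the knot complements $N_i-\gamma_i$ also have limit $\mu$. This is (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Rational}]
If $\beta(\mu)=0$, then any sequence of finite volume manifolds with limit $\mu$ satisfies the rational form of (3). Conversely, computing $\beta(\mu)$ along a sequence of rational homology spheres gives zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Covers}]
Let $M=\widehat M/Q$. Choose a nested sequence of finite index normal subgroups $Q_i$ with trivial intersection, and let $M_i=\widehat M/Q_i$. These manifolds have limit $\widehat M$. A finitely generated group that is not virtually cyclic has superlinear growth \cite{Justin}, so $\widehat M$ does too.

By L\"uck's approximation theorem, $\dim H_1(M_i;\QQ)/[Q:Q_i]$ converges to the first $L^2$-Betti number of the cover. This vanishes exactly when $\widehat M$ has no nonzero square integrable harmonic 1-form; see \cite{Luck} for both facts. So (1) follows from Corollary~\ref{Cor:Rational}.

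For (2), suppose $\widehat M$ is a limit of integral homology spheres. Then it is a geometric limit of them, so its compact subsets embed in them. This in turn implies that for every prime $p$ the intersection pairing
\begin{equation}\label{Eqn:Pairing}
H_1(\widehat M;\FF_p)\times H_2(\widehat M;\FF_p)\to\FF_p
\end{equation}
vanishes. It remains to show that if \eqref{Eqn:Pairing} vanishes and $Q$ is amenable, then $\dim H_1(M_i;\FF_p)=o([Q:Q_i])$. We use coefficients in $\FF_p$.

For any compact 3-dimensional submanifold $Y\subset\widehat M$, the vanishing says that $H_2(Y)\to H_2(Y,\bdy Y)$ is zero. Thus $H^1(Y)\cong H_2(Y,\bdy Y)$ injects into $H_1(\bdy Y)$. Triangulate $M$ with $k$ vertices and lift the triangulation. For a F{\o}lner set $\Phi\subset Q$, let $Y_\Phi$ be the union of the $\Phi$-translates of a fundamental subcomplex. The boundary of a regular neighborhood of $Y_\Phi$ has $o(|\Phi|)$ cells, so $\dim H^1(Y_\Phi)=o(|\Phi|)$. The space of 1-cocycles on $Y_\Phi$ therefore has dimension at most $(k+o(1))|\Phi|$.

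For large $i$, the complex $Y_\Phi$ embeds in $M_i$. The space of 1-cocycles on $M_i$ has dimension
\[ z=k[Q:Q_i]-1+\dim H^1(M_i). \]
Choose $z$ edges on which cocycles take arbitrary values. Each of the $[Q:Q_i]$ translates of $Y_\Phi$ contains at most $(k+o(1))|\Phi|$ of these edges, and each edge lies in at least $|\Phi|$ translates. So $z\leq(k+o(1))[Q:Q_i]$, where the error tends to zero along a F{\o}lner sequence. This is the required bound, and Theorem~\ref{Thm:Main} completes the proof of (2).

For (3), recall that the Alexander polynomial is the greatest common divisor of the maximal minors of a presentation of $H_1(\widehat M;\ZZ)$ over $\ZZ[Q]$. It is nonzero modulo $p$ exactly when $H_1(\widehat M;\FF_p)$ is a torsion $\FF_p[Q]$-module. The values of \eqref{Eqn:Pairing} are the coefficients of the equivariant intersection pairing, which takes values in $\FF_p[Q]$ and, by Poincar\'e duality, becomes perfect over the field of fractions. Hence \eqref{Eqn:Pairing} vanishes exactly when that module is torsion. We have just shown that its vanishing for all $p$ is equivalent to the conditions in (2).
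\end{proof}

\end{document}
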